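\documentclass[aps,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bj}{\mathbf{j}}

\begin{document}

\title{Universal Quantum Graphs without Supersymmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an elementary proof that large, completely connected,
time-reversal invariant quantum graphs with mixing classical dynamics
and small vertex amplitudes have the level and $S$-matrix correlation
functions of the Gaussian Orthogonal Ensemble, to all orders. The
bonds are closed one at a time in random order, which turns the
scattering matrix into a martingale. Two examples show that the
smallness of the amplitudes cannot be omitted.
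\end{abstract}

\maketitle

{\it Introduction}. Bohigas, Giannoni, and Schmit~\cite{BGS}
conjectured that classical chaos forces random-matrix statistics on a
quantum spectrum. For the two-point function, support has come from
periodic orbits~\cite{Mue} and, on quantum graphs~\cite{KS}, from
supersymmetry~\cite{GA}. Pluha\v r and Weidenm\"uller~\cite{PW}
extended the second approach to all correlation functions of levels
and of the $S$ matrix, and obtained those of the Gaussian Orthogonal
Ensemble (GOE). Their argument combines the color-flavor
transformation, a saddle-point manifold, and a Gaussian estimate of
the massive modes. That estimate was taken up again in
Refs.~\cite{PW2,W}. We know of no version with controlled errors.
Maltsev and Osman~\cite{MO}, who compute mesoscopic variances for two
ensembles of graphs, describe the general problem as open.

Here the theorem of Ref.~\cite{PW} is proved with Schur complements and
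martingales. We cut all bonds open and close them again in random
order. (1)~The amplitudes between the bonds that are still open stay
small. (2)~The wave on a randomly chosen closed bond is Gaussian.
(3)~The orthogonal invariance that results, together with the
invariance under bond phases, singles out the circular orthogonal
ensemble (COE). (4)~A shift of the wave number can be imitated on a
finite number of bonds.

Several ingredients have precedents. The closing map is Neretin's
projection of unitary groups~\cite{Ner}. Martingale proofs of local
laws appear in Ref.~\cite{vSW}. The barrier formula and the imitation
of energy by a stub come from Refs.~\cite{Bro,BB}. Closest to step~(3)
is the work of He, Huang, and Wang~\cite{HHW} on adjacency matrices of
random regular graphs (see also Ref.~\cite{OAI}). They combine
rotations of Gaussian eigenvectors with a switching symmetry and then
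apply the loop equations of Ref.~\cite{BH}. We use none of these
universality theorems.

\medskip
{\it Graphs}. Each pair of the $V$ vertices is joined by one bond $b$
of length $L_b$, so there are $B=V(V-1)/2$ bonds. In an open graph,
each of the first $\Lambda$ vertices also carries a channel. Vertex
$\alpha$ maps incoming to outgoing amplitudes by a symmetric unitary
matrix $\Gamma^{(\alpha)}$. Its elements are called $\sigma^{(\alpha)}$
(bond to bond), $\tau^{(\alpha)}$ (channel to bond), and
$\rho^{(\alpha)}$ (channel to channel). We keep $\Lambda$ and the
$\rho^{(\alpha)}$ fixed, and choose the phases of the channels so that
$0\le\rho^{(\alpha)}<1$.

On the $2B$ directed bonds, let $\Sigma$ collect the
$\sigma^{(\alpha)}$, let $\mathcal T$ collect the $\tau^{(\alpha)}$,
and let $\sigma_1$ reverse directions. Let $\zeta$ be diagonal with
elements $\zeta_b=e^{ikL_b}$, where $k$ is the wave number. The levels
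of a closed graph are the zeros of $\xi$, and an open graph has the
scattering matrix $S$:
\begin{equation}
\xi=\det(1-\zeta\sigma_1\Sigma),\qquad
S=\rho+\mathcal T(\zeta^{-1}\sigma_1-\Sigma)^{-1}\mathcal T^T .
\end{equation}
The mean level spacing is $\pi/\sum_bL_b$. A shift of $k$ by $x$ mean
spacings multiplies $\zeta_b$ by $e^{i\pi x\ell_b}$, where
$\ell_b=L_b/\sum_cL_c$. This defines $S(x)$ and
\begin{equation}
G(x)=1+\frac{i}{\pi}\,\frac{d}{dx}\ln\xi(x).
\end{equation}
The $(P,Q)$ correlation functions are the averages over $k$ of products
of $P$ factors $G(x_p)-1$ and $Q$ complex conjugate factors, or of the
same products of elements of $S-\rho$. The average runs over $[0,k_0]$,
and $k_0\to\infty$ is taken before $V\to\infty$.

\medskip
{\it Classical Limit}. The Perron-Frobenius matrix $\cF$ consists of
the squared moduli of the elements of $\sigma_1\Sigma$. We assume the
following, with constants independent of $V$.

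(i) The $L_b$ are rationally independent, and
$0<L_{\min}\le L_b\le L_{\max}$.

(ii) {\it Mixing.} All eigenvalues of $\cF$ but one, counted with
multiplicity, have modulus at most $1-a_0<1$.

(iii) {\it Small amplitudes.} For each $q\ge1$, every row of every
vertex matrix obeys
$\sum_\gamma|\Gamma^{(\alpha)}_{\beta\gamma}|^{2q}\le C_qV^{1-q}$, the
element $\rho^{(\alpha)}$ being left out.

Conditions (i) and (ii) are those of Ref.~\cite{PW}. Condition (iii)
says that the amplitudes are of order $V^{-1/2}$ in the sense of
moments. Ref.~\cite{PW} uses this property of $\sigma^{(\alpha)}$ below
its Eq.~(7), where it is regarded as generic. We must assume it, and
for $\tau^{(\alpha)}$ as well: the Discussion shows that the theorem is
false otherwise.

\smallskip
{\bf Theorem.} {\it Assume (i)--(iii) and let $V\to\infty$. For closed
graphs, the unfolded levels converge in law to the GOE point process,
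and all $(P,Q)$ level correlation functions converge to those of the
GOE. The convergence is pointwise for $\Im x_p>0$ and holds in the
sense of distributions on the real axis. For open graphs, all $(P,Q)$
$S$-matrix correlation functions converge, for $\Im x_p\ge0$, to those
of the GOE with the same average $S$ matrix.}
\smallskip

Below, $\|\cdot\|$ is the operator norm, $|\cdot|$ is the Euclidean
(Hilbert-Schmidt) norm, a bar denotes complex conjugation, and a star
denotes the adjoint. Constants $C$ may depend on those in (i)--(iii),
on $\Lambda$ and $\rho$, and on auxiliary exponents. They never depend
on $V$, $n$, or $m$.

\medskip
{\it Averages. Closing of Bonds}. By (i) and Weyl's equidistribution
theorem, the average over $k$ is an average $\E$ over independent
uniform phases $\zeta_b$. The letter $k$ is free from now on.

Let $U=\left(\begin{smallmatrix}r&Y\\Y^T&X\end{smallmatrix}\right)$ be
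symmetric and unitary. To {\it close} its second group of indices with
a symmetric unitary $u$ is to feed the outgoing amplitudes, multiplied
by $u$, back in. The result $S=r+Y(u^{-1}-X)^{-1}Y^T$ is symmetric and
unitary. Closings may be performed in any order. If $\|r\|<1$, put
$t=(1-r\bar r)^{1/2}$, and let $U^\circ$ have the blocks $0$, $t^{-1}Y$,
and $X+Y^T\bar rt^{-2}Y$ in place of $r$, $Y$, and $X$. Multiplying out
shows that $U^\circ$ is symmetric and unitary, and that its closure
$S^\circ$ obeys the barrier formula
\begin{equation}
S=r+tS^\circ(1+\bar rS^\circ)^{-1}t^T. \label{barrier}
\end{equation}

We apply this with $r=\rho$ to the direct sum of the vertex matrices,
and call the new matrix $\Gamma$. Only the vertices with channels
change, and (iii) persists. Let $w$ be a symmetric unitary square root
of $\sigma_1$ on each bond and $1$ on the channels, and put
$U_*=w\Gamma w$. Closing every bond $b$ of $U_*$ with the scalar
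$\zeta_b$ yields $S^\circ$. For a closed graph,
$\xi=\det(1-\zeta U_*)$. In that case we single out one bond $b_0$,
never close it, and count its two directions as $\Lambda=2$ channels.
Then $S^\circ$ is defined in both cases.

A {\it site} is a bond (two indices) or a channel (one index), and
$U_{jk}$ is the block between sites $j$ and $k$. We close the bonds in
uniformly random order. ``Time $n$'' is the moment when $n$ bonds remain
to be closed, so $n$ decreases. The matrix at that time is $U_n$, of
dimension $d=2n+\Lambda$. The next step, marked by a prime, draws one of
the $n$ bonds, $a$, and its phase $\zeta$:
\begin{equation}
U'_{jk}=U_{jk}+U_{ja}\theta U_{ak},\qquad
\theta=\zeta(1-\zeta U_{aa})^{-1}. \label{step}
\end{equation}
We write $\E_n$ for the average over this step and $\E_\zeta$ for the
average over its phase. If $\|U_{aa}\|<1$, then $\E_\zeta\theta=0$.

A wave is a pair $(\mathcal I,\mathcal O)$ with
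$\mathcal O=U_*\mathcal I$ and $\mathcal I_c=\zeta_c\mathcal O_c$ on all
closed bonds $c$. Almost surely it is determined by $\mathcal I$ on the
open sites. Time reversal maps it to the wave
$(\bar{\mathcal O},\bar{\mathcal I})$. A {\it probe} is a linear
functional on waves that is real on time-reversal invariant waves. If
it is written as $v^T\mathcal I$ on the open sites, reality means
$U_n\bar v=v$. Closing a bond merely restricts the functional, so a
probe remains a probe, and
\begin{equation}
v'_j=v_j+U_{ja}\theta v_a. \label{probe}
\end{equation}
Write $\zeta_c=\omega_c^2$ with $\omega_c$ uniform. For a closed bond
$c$, the two components of $\bar\omega_c\mathcal I_c$ are probes. They
form a $d\times2$ matrix $v^c$ that does not depend on the order of
closing. If $c$ is closed last, $v^c_j=\bar\omega_cU_{jc}\theta$.
Unitarity gives the telescoping sum
\[
\E_\zeta\sum_{j\ne a}|U_{ja}\theta y|^2
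=\sum_{l\ge0}\big(|U_{aa}^ly|^2-|U_{aa}^{l+1}y|^2\big)\le|y|^2 .
\]
Hence
\begin{equation}
\E_n|v'|^2\le|v|^2,\qquad \E|v^c|^2\le2, \label{flux}
\end{equation}
with equality unless the block being closed has an eigenvalue of
modulus one.

\medskip
{\it Decay of Classical Modes}. For block-diagonal matrices $X=(X_j)$
on the open sites define
\[
(\cP_nX)_j=\sum_kU_{jk}X_kU_{jk}^* .
\]
This is the block-diagonal part of $UXU^*$. Thus $\cP_n$ is a
contraction for $|\cdot|$, fixes the unit matrix, and preserves the
trace. Let $\cH_n$ be the space of traceless $X$, let $\Pi_n$ be the
orthogonal projection onto it, and let $\cR_n=(1-\cP_n)^{-1}$ on
$\cH_n$. The spaces $\cH_n$ are nested. A subscript $*$ refers to the
initial time. Put
\[
\psi_n=\max_{j,k}|U_{jk}|^2,\qquad \eta_n=(n/B)^{1/2}+n^{-1/16}.
\]

{\bf Lemma 1.} {\it For large $V$, $\|\cR_*\|\le C$. With probability
$1-O(\exp(-V^{1/3}))$, $\|\Pi_n(\cR_*-1)\Pi_n\|\le C\eta_n$ for all
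$n\ge1$.}
\smallskip

Since $U_*=w^{-1}\sigma_1\Gamma w$, we may work with $\sigma_1\Gamma$. A
block joining two different sites has at most one nonzero element, and
the diagonal block of a bond is antidiagonal. So $\cP_*$ acts
separately on the off-diagonal and the diagonal elements of the $X_j$.
On the former it has norm $O(V^{-1/2})$. On the latter it is the doubly
stochastic matrix $\cF_0$ of squared moduli of $\sigma_1\Gamma$.

Regard a channel as a loop $(\alpha\alpha)$, and extend $\cF$ by zeros.
The only two-step path from $(\alpha\beta)$ to $(\gamma\delta)$ passes
through $(\beta\gamma)$. By (iii) with $q=2$, each row and each column
of $\cF^2$ and of $\cF_0^2$ has squared norm at most $C/V^2$. The two
matrices differ only within $O(V)$ rows and $O(V)$ columns. Therefore
$|\cF_0^2|\le C$ and $|\cF_0^2-\cF^2|\to0$.

We use two facts about $\det_2(1-A)=\det[(1-A)e^A]$~\cite{DS}. On any
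ball $|A|\le C$, uniformly in the dimension, this function is bounded
and Lipschitz, and $|\det_2(1-A)|\,\|(1-A)^{-1}\|$ is bounded
(Carleman's inequality). Any subsequence of $V$ thus has a further one
along which $\det_2(1-z\cF^2)$ and $\det_2(1-z\cF_0^2)$ tend to the same
entire function, equal to $1$ at $z=0$. By (ii) and Hurwitz's theorem,
the limit has at most a simple zero at $z=1$. But
\[
{\det}_2(1-z\cF_0^2)=(1-z)e^z\,{\det}_2(1-zA),
\]
where $A$ is the restriction of $\cF_0^2$ to vectors of sum zero. Hence
$\det_2(1-A)$ stays away from zero. Carleman's inequality bounds
$(1-A)^{-1}$, and with it $\cR_*$.

On the diagonal elements, $\cR_*-1=\cF_0+\cF_0^2\cR_*$. The row bound
gives $\|\Pi_n\cF_0^2\|\le C(n/B)^{1/2}$. By Hoeffding's inequality for
sampling without replacement~\cite{Hoe}, with the stated probability
each vertex has at most $CV(n/B+V^{-1/4})$ open sites, for all $n$. By
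Cauchy-Schwarz and (iii), the row and column sums of $\cF_0$ over the
open sites are then at most $C(n/B+V^{-1/4})^{1/2}\le C\eta_n$. This
bounds $\|\Pi_n\cF_0\Pi_n\|$ and proves the lemma.

\smallskip
{\bf Lemma 2.} {\it Fix $0<\epsilon<1/3$ and $D>0$. With probability at
least $1-Cm^{-D}$, for all $n\ge m$,}
\begin{equation}
\psi_n\le\min(n,V)^{-1+\epsilon},\qquad \|\cP_n\Pi_n\|\le C\eta_n.
\label{local}
\end{equation}

We may assume that $m$ is large. Call time $n$ good if the bound on
$\psi_n$ and the bound of Lemma~1 hold at that time, and if
$\|\cR_n-\Pi_n\cR_*\Pi_n\|\le n^{-1/16}$. The initial time is good by
(iii). We stop at the first time that is not good. At a good time
$\psi_n\le n^{-1/3}$, $\|\theta\|\le2$, and $\|\cR_n\|\le C$. The second
bound in (\ref{local}) holds too, because $\cP=(1-\cP)(\cR-1)$ on
$\cH_n$.

We first follow $\cR$. Expanding $\theta$ in powers of $\zeta$ gives
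\[
\E_\zeta\cP'=\cP+\cP_{\cdot a}(1-\cP_{aa})^{-1}\cP_{a\cdot}.
\]
So $1-\E_\zeta\cP'$ is a Schur complement of $1-\cP$, and its inverse on
$\cH'$ is $\Pi'\cR\Pi'$. Put $\Delta=\cP'-\E_\zeta\cP'$, extended by zero
to site $a$. It obeys $\Delta=\Pi'\Delta\Pi'$. For $X_a=0$ and
$Y=UXU^*$,
\[
(\cP'X-\cP X)_j=U_{ja}\theta Y_{aj}+Y_{ja}\theta^*U_{ja}^*
+U_{ja}\theta Y_{aa}\theta^*U_{ja}^* .
\]
By unitarity, row $a$ and column $a$ of $Y$ have squared norms at most
$\sum_k|U_{ak}|^2|X_k|^2$. Hence
$|\Delta X|^2\le C\psi_n\sum_k|U_{ak}|^2|X_k|^2$. The same is true of
$\Delta^*$, which belongs to $\bar U$. Consequently
\[
\|\Delta\|\le C\psi_n,\qquad
\|\E_n\Delta^*\Delta\|+\|\E_n\Delta\Delta^*\|\le C\psi_n/n .
\]
In particular $\|\cR'\|\le C$. The resolvent identity gives
\[
\cR'=\Pi'(\cR+W_n)\Pi',\qquad
W_n=\cR\Delta\cR+\cR\Delta\cR'\Delta\cR .
\]
The increment $W_n$ satisfies the same bounds as $\Delta$. Its first
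term has mean zero, so Cauchy-Schwarz gives $\|\E_nW_n\|\le C\psi_n/n$.
Moreover $\cR_n=\Pi_n(\cR_*+\sum_{l>n}W_l)\Pi_n$.

Consider a martingale of $N\times N$ matrices with increments of norm at
most $R$ and both predictable quadratic variations of norm at most
$\sigma^2$. The matrix Freedman inequality~\cite{Tro} says that its norm
ever exceeds $t$ with probability at most
$2N\exp[-t^2/(2\sigma^2+2Rt/3)]$. We apply it to $W_l-\E_lW_l$ on each
dyadic range of $l$, with $N\le Cl$, with $R,\sigma^2\le Cl^{-1/3}$, and
with $t=l^{-1/8}$. Except with probability $Cm^{-D}$, we obtain
$\|\sum_{l>n}W_l\|\le Cn^{-1/8}\le n^{-1/16}$ for all $n\ge m$ up to and
including the stopping time.

Next we follow the amplitudes. Put $f_{jk}=|U_{jk}|^2$ and
$Z=\sum_{jk}f_{jk}^q$ for a large integer $q$. The increment in
(\ref{step}) has mean zero and squared norm at most $4f_{ja}f_{ak}$.
Taylor's formula therefore gives
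\[
\E_nZ'\le Z+\frac Cn\sum_{jk}f_{jk}^{q-1}(f^2)_{jk}
+\frac Cn\psi_n^{q-1}Z .
\]
The matrix $f$ represents $\cP$ on scalar blocks. Thus $f=f_0+f_1$,
where $f_0$ has elements $O(1/n)$ and $\|f_1\|\le C\eta_n$. The absolute
row sums of $f_1$ are bounded, so by Riesz-Thorin interpolation its norm
on $\ell^q$ is at most $C\eta_n^{2/q}$. We use H\"older's inequality for
the part $f_1f$ of $f^2$. For the part $f_0f=O(1/n)$ we use
$f_{jk}^{q-1}/n\le n^{-1/q}f_{jk}^q+n^{1-q}$. The result is
\[
\E_nZ'\le(1+C\eta_n^{1/q}/n)Z+Cn^{2-q}.
\]
Now $\sum_n\eta_n^{1/q}/n\le C$, and $Z_*\le CV^{3-q}$ by (iii). So
$Z_n$, restricted to the event that all earlier times were good, has
mean at most $C\min(n,V)^{3-q}$. By Markov's inequality, we stop at time
$n$ because of $\psi_n$ with probability at most
$C\min(n,V)^{3-\epsilon q}$. Since $\min(n,V)\ge\sqrt n$, summing over
$n\ge m$ proves the lemma when $q$ is large.

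\medskip
{\it Gaussian Waves}. We define two measures on pairs of probes at time
$n=V$. The measure $\mu$ is the law of $v^c$, where $c$ is drawn from
the closed bonds, either uniformly or with weights proportional to
$\ell_c$. Under $\gamma$, the two probes are independent isotropic
Gaussian vectors in the real space $\{v:U\bar v=v\}$, each with
covariances $\int vv^*d\gamma=1/d$ and $\int vv^Td\gamma=U/d$. At later
times both measures are transported by the linear map (\ref{probe}).
Thus $\gamma$ remains the law of two independent, identically
distributed Gaussian probes.

\smallskip
{\bf Lemma 3.} {\it At any fixed time $m\ge0$, every moment of
$\mu-\gamma$ tends to zero in probability as $V\to\infty$.}
\smallskip

Fix the order $p$ of the moment. For each slot $s=1,\dots,p$ fix one of
the two probes and call it $v^s$. A {\it pattern} $\lambda$ consists of
a sign for each slot and a partition of the slots into $|\lambda|$
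groups. With $v^{s,+}=v^s$ and $v^{s,-}=\bar v^s$, put
\[
M(\bj)=\int\bigotimes_sv^{s,\pm}_{j_s}\,d(\mu-\gamma),\qquad
N_\lambda=n^{p-|\lambda|}\sum_\bj|M(\bj)|^2 .
\]
The sum runs over tuples of open sites that are constant on each group.
Different groups may carry the same site. Let $b_\lambda$ count the
{\it neutral pairs}, that is, the groups of two slots with opposite
signs. The integer $e_\lambda=p-|\lambda|-b_\lambda$ is nonnegative. It
vanishes exactly when all groups are singletons or neutral pairs, and we
then call $\lambda$ {\it marginal}.

Suppose that $n\le V$ is large and $\psi_n\le\psi:=n^{-1+\epsilon}$. We
claim that
\begin{equation}
\E_nN'_\lambda\le\Big(1-\frac{e_\lambda}n\Big)N_\lambda
+C\psi\sum(N_{\lambda_1}N_{\lambda_2})^{1/2}
+C\psi^{3/2}\max_{\lambda_1}N_{\lambda_1}. \label{key}
\end{equation}
Here the sum runs over patterns with
$|\lambda_1|+|\lambda_2|>2|\lambda|$, both marginal if $\lambda$ is. We
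call the last term the remainder.

By (\ref{probe}), $M'=\sum_JM_J$, where $J$ runs over sets of slots. To
obtain $M_J$, set the indices in $J$ equal to $a$ and apply
$U_{j_sa}\theta$, or its conjugate, to each slot $s\in J$. We must
estimate the terms
$n^{p-|\lambda|}\E_n\sum_\bj\langle M_J,M_{J'}\rangle$, with $\bj$
avoiding $a$. Such a term is essentially $n^p$ times an average over
independent uniform indices. By Cauchy-Schwarz it is at most
\begin{equation}
C\psi^{(|J|+|J'|)/2}(N_{\lambda_J}N_{\lambda_{J'}})^{1/2}, \label{cs}
\end{equation}
where $\lambda_J$ arises from $\lambda$ by detaching $J$ as a group of
its own. Forcing two indices to agree changes the patterns and gains a
further factor $1/n$.

Terms with $|J|+|J'|\ge3$ therefore belong to the remainder. Terms with
$|J|+|J'|=1$ vanish, since $\E_\zeta\theta=0$. If $|J|+|J'|=2$, we may
replace $\theta$ by $\zeta$ and allow $\bj$ to contain $a$, at the cost
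of the remainder. If such a term has $|J|=2$ or $|J'|=2$, the phase
average removes it unless the two signs are opposite. For a group $g$,
let $D_g$ be $1/n$ times the part of $N_\lambda$ in which $g$ sits on a
bond yet to be closed. The surviving terms are these.

(a) $J=J'=\emptyset$. The removal of site $a$ leaves
$N_\lambda-\sum_gD_g$, up to the remainder.

(b) $J=J'=g$, a singleton group. Since $\sum_jU_{ja}^*U_{ja}=1$, this
term equals $D_g$.

(c) One of $J,J'$ is a neutral pair $g$ of $\lambda$, and the other is
empty. In the two slots of $g$, $M$ is a block-diagonal matrix $X$. Let
$\tilde X$ be its part on the bonds yet to be closed. The two terms are
built from $(2/n)\Re\langle\cP\tilde X,X\rangle$, which is at most
$(|\tilde X|^2+|X|^2)/n$. Together they are at most $D_g+N_\lambda/n$.

(d) Some singleton $s$ of $\lambda$ lies in exactly one of $J,J'$. The
sum over $j_s$ can be carried out, because probes obey
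$\sum_jU_{ja}^*v_j=\bar v_a$. It collapses to a single term, with the
index $a$ and the opposite sign in slot $s$. One factor $\psi^{1/2}$ in
(\ref{cs}) is thereby replaced by $1/n$, so the term belongs to the
remainder.

(e) In all other cases, neither $J$ nor $J'$ contains a whole group.
Then $|\lambda_J|+|\lambda_{J'}|>2|\lambda|$, and both patterns are
marginal if $\lambda$ is. We use (\ref{cs}).

Cases (a)--(c) total at most $(1+b_\lambda/n)N_\lambda$. The change of
normalization from $n$ to $n-1$ supplies the factor
$(1-1/n)^{p-|\lambda|}$. This proves (\ref{key}).

Put $\delta=1/(100p)$ and take $\epsilon\le\delta/4$. Define
$\cL_n=\sum_\lambda w_\lambda N_\lambda$, with
$w_\lambda=n^{\delta|\lambda|}$ for marginal $\lambda$ and
$w_\lambda=n^{\delta|\lambda|-1/8}$ otherwise. In the second case,
$e_\lambda\ge1$ absorbs the growth of the weight in one step. In the sum
in (\ref{key}),
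$w_\lambda\le n^{-\delta/2}(w_{\lambda_1}w_{\lambda_2})^{1/2}$. The
ratio of any two weights is at most $n^{1/4}$. Hence
\begin{equation}
\E_n\cL_{n-1}\le(1+Cn^{-1-\delta/4})\cL_n . \label{lyap}
\end{equation}

We now show that $\cL_V\to0$ in probability. Until then, $n=V$, and we
discard events of probability $O(V^{-D})$ with $D$ large. A uniformly
chosen closed bond may be taken to be the last one closed. Lemma~2 and a
union bound thus give $|v^c_j|^2\le C\psi$ for all $c$ and $j$. So
$N_\lambda\le CV^{p\epsilon}$ for every pattern.

Let $\lambda$ be marginal. For a singleton $g=\{s\}$ put
$X_g=v^{s,\pm}$ and $X_g^0=0$. For a neutral pair $g=\{s,t\}$ with signs
$+,-$, put $X_g=V^{1/2}(v^s_jv^{t*}_j)_j$. Let $X_g^0$ be $V^{1/2}/d$
times the unit matrix if $s$ and $t$ refer to the same probe, and zero
otherwise. Then $N_\lambda=|\int\bigotimes_gX_g\,d(\mu-\gamma)|^2$. We
compare each of the two integrals with $\bigotimes_gX_g^0$.

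For $\gamma$, the squared norm of the difference is $O(\psi)$ by Wick's
formula. Indeed, a contraction between different groups at different
sites gains a factor $\psi^{1/2}$, and coinciding sites make up a
fraction $O(1/V)$ of the tuples.

For $\mu$, expand in $Y_g=X_g-X_g^0$. The squared norm of the difference
is at most $CV^{p\epsilon}$ times a sum, over $g$, of the averages of
$|\langle Y_g(v^c),Y_g(v^{c'})\rangle|$ over independent $c,c'$. As
$\ell_c\le C/B$, it suffices to treat uniform $c,c'$. The case $c=c'$
has probability $O(1/B)$. Otherwise we take $c,c'$ to be the last two
bonds closed. In terms of $U=U_{V+2}$, they are a uniform pair of open
bonds, and $v^c_j=\omega_cU_{jc}+O(\psi)$. For a singleton, the
orthogonality of the columns of $U$ bounds the inner product by
$CV\psi^{3/2}$. For a neutral pair, let $E_c$ be the appropriate matrix
unit at site $c$. Blockwise,
$V^{-1/2}Y_g(v^c)=\cP\Pi E_c+O(\psi^{3/2})$. The inner product is
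therefore
\[
V\langle\cP\Pi E_c,\cP\Pi E_{c'}\rangle+O(V^2\psi^{5/2}).
\]
The $E_{c'}$ are orthonormal, and $|\cP\Pi E_c|^2\le2\psi$. By Bessel's
inequality, the mean square over $c'$ of the first term is at most
$CV\psi\|\cP\Pi\|^2\le CV^{\epsilon-1/8}$.

Altogether, marginal patterns have
$\E N_\lambda\le CV^{(p+1)\epsilon-1/16}$. The weights are at most
$V^{1/100}$, and nonmarginal ones carry an extra $V^{-1/8}$. So
$\cL_V\to0$ in probability.

By (\ref{lyap}) and Lemma~2, for large fixed $m'$ we have $\cL_{m'}\to0$
in probability outside an event of probability $C/m'$. The pattern made
of singletons controls the whole moment tensor. The tensor at time $m$
arises from that at time $m'$ by a linear map, which is tight by
(\ref{flux}). Letting $m'\to\infty$ proves the lemma.

\medskip
{\it Circular Ensemble}. The COE is the unique law on symmetric unitary
matrices that is invariant under $U\mapsto WUW^T$ for all unitary $W$.
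List the $n$ remaining bonds in random order and put
$\hat U_n=\omega U_n\omega$, with $\omega=1$ on the channels. Closing a
bond of $\hat U_n$ now means closing it with the unit matrix.

\smallskip
{\bf Lemma 4.} {\it For fixed $n\ge0$, $\hat U_n$ converges in law to
the COE of dimension $\Lambda+2n$.}
\smallskip

Pass to a subsequence along which every $\hat U_n$ converges in law, and
use the same symbol for the limit. The limits are invariant under bond
phases and bond permutations. Because of the phases, closing is almost
surely a continuous operation. So closing any $m$ bonds of
$\hat U_{n+m}$ gives the law of $\hat U_n$. By Lemma~2, the elements of
$\hat U_{n+m}$ tend to zero in probability as $m\to\infty$.

Split the bonds of $U=\hat U_{n+m}$ into a set $\mathcal C$ of $n$ bonds
and a set $\mathcal A$ of $m$ bonds. For any set $\mathcal C$ let
\[
\Phi_{\mathcal C}(U)=(U^{-1}-1_{\mathcal C})^{-1}
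=U+U_{\cdot\mathcal C}(1-U_{\mathcal C\mathcal C})^{-1}U_{\mathcal C\cdot}.
\]
These maps are injective and commute with each other. With
$r=U_{\mathcal C\mathcal C}$,
\[
\Phi_{\mathcal C}(U)=
\begin{pmatrix}\hat U_m&v\\v^T&r(1-r)^{-1}\end{pmatrix},
\]
where $v$ consists of the $2n$ probes of the bonds in $\mathcal C$.

Before the limit is taken, and given the state at time $m$, these bonds
supply $n$ independent samples from the uniform $\mu$, up to an error
$o(1)$ in total variation. The covariance of $\gamma$ is tight by
(\ref{flux}), and a Gaussian law is determined by its moments. By
Lemma~3, the limit law of $(\hat U_m,v)$ is therefore invariant under
$v\mapsto vO$ for $O\in{\rm O}(2n)$.

Now apply $\Phi_{\mathcal A}$ and keep only the channels and
$\mathcal C$. Since the maps commute, the result has the law of
$\Phi_{\mathcal C}(\hat U_n)$. It is the sum of
$0\oplus r(1-r)^{-1}$ and an ${\rm O}(2n)$-equivariant function of
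$(\hat U_m,v)$. The first summand tends to zero as $m\to\infty$. Hence
the law of $\Phi_{\mathcal C}(\hat U_n)$, and so that of $\hat U_n$, is
invariant under ${\rm O}(2n)$.

The matrices $W\in{\rm U}(2n)$ for which
$U\mapsto(1\oplus W)U(1\oplus W)^T$ preserves the law of $\hat U_n$ form
a closed group. It contains ${\rm O}(2n)$ and the bond phases. Its Lie
algebra thus contains the real antisymmetric matrices and $i$ times
every real orthogonal projection of rank two. For $n\ge2$ these span
$\mathfrak u(2n)$, so the group is ${\rm U}(2n)$.

Apply this invariance to $\hat U_{n+m}$. It shows that we obtain the law
of $\hat U_n$ also by closing $\mathcal A$ with an independent COE
matrix $u$. Let $r$ now denote the block of $\hat U_{n+m}$ on the other
$d=\Lambda+2n$ indices, and suppose first that $r=0$. A unitary
transformation of $\mathcal A$, which $u$ absorbs, brings $\hat U_{n+m}$
to the form
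$\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\oplus X$. The
closure is then the matrix $u$ with its last $2m-d$ indices closed by
$X$. Its law is ${\rm U}(d)$-invariant, so it is the COE. For small $r$,
Eq.~(\ref{barrier}) shows that the closure lies within $C\|r\|$ of a COE
matrix. Since $r\to0$ as $m\to\infty$, the lemma follows.

\medskip
{\it Random-Matrix Approach}. We recall the limits of the classical
ensembles~\cite{Meh,VWZ,AW}. Let $x_j$ be the bulk point process of the
GOE with density one, and let $g_j$ be independent standard Gaussian
vectors in $\mathbb R^\Lambda$. With symmetric summation, put
\begin{equation}
G_\infty(x)=\frac i\pi\sum_j\frac1{x-x_j},\qquad
K(x)=\frac i\pi\sum_j\frac{g_jg_j^T}{x-x_j},\qquad
S_\infty=\frac{1-K}{1+K}.
\end{equation}
The unfolded eigenvalues of both the GOE (at the band center) and the
COE converge to the $x_j$. The eigenvectors form an independent Haar
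orthogonal matrix, so finitely many of their components converge, after
scaling, to the $g_j$. In sums such as $K$, the terms with $|x_j|>R$ are
negligible for large $R$. Their variance given the eigenvalues is
$O(1/R)$, and their conditional mean is small by spectral rigidity.

It follows that the normalized trace of the GOE resolvent tends to
$G_\infty$. Its moments converge as well, by the local law of
Ref.~\cite{BMP}. The GOE scattering matrix of Ref.~\cite{VWZ} with
average $\rho$ tends to (\ref{barrier}) with $r=\rho$ and
$S^\circ=S_\infty$.

Let $u$ be a COE matrix of dimension $\Lambda+2m$, and let $S_m(x)$ arise
by closing its last $2m$ indices with $z=e^{i\pi x/m}$. Then
$(1+zS_m)/(1-zS_m)$ is the channel block of $(1+zu)/(1-zu)$. By the
spectral decomposition of $u$, this block tends to $K(x)$. The law of
$S_m$ is unchanged by a constant phase factor. Hence $S_m\to S_\infty$ in
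law as $m\to\infty$, jointly at finitely many points with $\Im x\ge0$,
and $S_\infty$ has the same phase invariance.

\medskip
{\it Equivalence}. Let $\tilde\ell_c=1/m$ on the last $m$ bonds to be
closed, and $\tilde\ell_c=0$ elsewhere. Let $\tilde S(x)$ be $S^\circ(x)$
with $\tilde\ell$ in place of $\ell$. It is the closure of $\hat U_m$
with $e^{i\pi x/m}$, so by Lemma~4 it converges in law to $S_m(x)$.

The derivative of $S^\circ$ with respect to $\arg\zeta_c$ is
$iv^cv^{cT}$, with $v^c$ taken at time $0$. The phase average is
translation invariant. Integrating along a straight line in the phases,
we get for real $x$
\begin{equation}
\E|S^\circ(x)-\tilde S(x)|\le
\pi|x|\;\E\Big|\sum_c(\ell_c-\tilde\ell_c)v^cv^{cT}\Big| . \label{shift}
\end{equation}

For uniform $c$, Lemma~4 with $n=1$ identifies the limit law of
$|v^c|^2$. The limit has mean $2$, because equality holds in
(\ref{flux}) for the COE. Before the limit the mean is at most $2$.
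Hence $|v^c|^2$ is uniformly integrable.

By Lemma~3 with $p=2$, the averages of $v^cv^{cT}$ with uniform weights
and with the weights $\ell_c$ both approach the same moment of $\gamma$
in probability. The bonds missing from $\mu$ have weight $O(1/V)$ and are
negligible by (\ref{flux}). By uniform integrability, the difference of
the two averages tends to zero in the mean. The sum with weights
$\tilde\ell_c$ is a sample mean of size $m$ for the uniform average. By
truncation and the law of large numbers, the right side of (\ref{shift})
vanishes when $V\to\infty$ and then $m\to\infty$.

The Poisson integral extends the vanishing of the left side to
$\Im x>0$, as both functions are bounded and analytic there. Thus
$S^\circ\to S_\infty$ in law, jointly at finitely many points. Since $S$
is bounded, Eq.~(\ref{barrier}) proves the theorem for open graphs.

For a closed graph let $y=\Im x>0$. Let $S_b(x)$ arise from $U_*$ by
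closing all bonds except $b$, and put
$u_b=\zeta_be^{i\pi x\ell_b}S_b(x)$. Then $\|u_b\|<1$. Schur's formula
gives
\[
G=\sum_b\ell_bh_b,\qquad h_b=\frac12\tr\frac{1+u_b}{1-u_b},
\]
because $2h_b$ is the trace of block $b$ of
$(1+\zeta U_*)/(1-\zeta U_*)$, taken at the shifted phases. Here
$\Re h_b\ge0$, and the average of $h_b$ over $\zeta_b$ is $1$. Since
$\Re G$ is the Poisson integral of the counting measure of the levels,
the levels have mean density exactly one.

The measure whose Poisson integral is $\Re h_{b_0}$ is supported on the
levels. Since $S_{b_0}=S^\circ$, the function $2h_{b_0}$ converges in law
to $\tr K$. That measure therefore converges vaguely to
$\frac12\sum_j|g_j|^2\delta_{x_j}$. In any joint subsequential limit, the
level process thus contains the process $x_j$. Its density is at most
one by Fatou's lemma, so the two processes coincide.

It remains to control moments, for which we adapt the spectral averaging
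of Ref.~\cite{CGK}. The function $\xi$ is $\det(1-u_b)$ times a factor
independent of $\zeta_b$. The argument of this determinant is harmonic
in $x$ and bounded by $\pi$, so its logarithmic derivative is at most
$C/y$. Hence $X=\Re G$ obeys $X\le X_b\le X+C/y$ for some $X_b$
independent of $\zeta_b$. Therefore
\[
\E X^{p+1}\le\sum_b\ell_b\,\E[X_b^p\,\Re h_b]
=\sum_b\ell_b\,\E X_b^p\le\E(X+C/y)^p .
\]
This gives $(\E X^p)^{1/p}\le1+Cp/y$ and $\E(X-1)^2\le C/y$. Multiply all
$\zeta_b$ by a common factor in the unit disc. Then $G-1$ is analytic in
that factor and vanishes at the origin. By M.~Riesz's theorem on
conjugate functions, the bounds on $X-1$ carry over to $G-1$, up to
constants.

The difference $G(x)-G(iR)$ is a sum over the levels whose terms decay
quadratically, so it converges in law along with them. As $R\to\infty$,
$G(iR)\to1$ in mean square uniformly in $V$, and $G_\infty(iR)\to1$ in
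probability. Thus $G\to G_\infty$ in law, jointly at finitely many
points, and all mixed moments converge. The moments are analytic in each
argument or its conjugate, and are bounded by $C\prod_p(1+1/\Im x_p)$.
Their boundary values therefore converge as distributions. This
completes the proof of the theorem.

\medskip
{\it Discussion}. The proof treats closed and open graphs together and
reaches all orders at once. Incommensurability provides the independent
phases. The spectral gap enters only through Lemma~1. The offsets $x_p$
are held fixed on the scale of the mean spacing. We claim no rate of
convergence and no uniformity for offsets that grow with $B$.

Condition (iii) cannot be dropped for closed graphs. Choose $cV^2$
triangles without common bonds, with $c>0$ small and each vertex in at
most $V/100$ of them. At two corners of each triangle, let the two sides
transmit perfectly into each other. At the third corner, reflect the
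antisymmetric combination of the two sides with amplitude $1$. At each
vertex, couple the symmetric combinations and the ordinary bonds (those
in no triangle) by a discrete Fourier matrix. All vertex matrices are
then symmetric and unitary.

A classical particle leaves a triangle for an ordinary bond within three
steps with probability close to $1/2$. Three more steps take it to any
given ordinary directed bond with probability of order $1/B$. So $\cF^6$
satisfies Doeblin's condition, and (ii) holds. But each triangle carries
an antisymmetric bound state whenever the product of its three phases is
$-1$. These levels are independent for different triangles and supply a
Poisson component of positive density. An interval of $\delta$ mean
spacings then holds two levels with probability at least of order
$\delta^2$, against $O(\delta^3)$ for the GOE. Such loop states are well
known~\cite{BL}, and Ref.~\cite{PW2} also excludes a class of bound
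states.

Nor can (iii) be dropped for $\tau^{(\alpha)}$. Let channels $1$ and $2$
be transmitted perfectly into the bond $(12)$, and couple all other
bonds by Fourier matrices. Then (ii) holds by the same argument, every
element of $\sigma^{(\alpha)}$ is $O(V^{-1/2})$, and $\rho=0$. Yet
$|S_{12}|=1$, while the GOE gives $\E|S_{12}|^2=1/3$.

\end{document}
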